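\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{lem}[Thm]{Lemma}
\newtheorem{corollary}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[Thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\pd}{\partial}
\newcommand{\tr}{\mathsf T}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\numberwithin{equation}{section}

\title[Reaction--diffusion equations from one boundary patch]{Determining the gauge class of a reaction--diffusion equation in arbitrary geometry from one boundary patch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the recovery of the reaction term $b(t,x,u)$ of a semilinear parabolic equation with smooth, anisotropic, time-dependent leading coefficients. Inputs and measurements are confined to the same arbitrary open part of the boundary, and no geometric hypothesis is made. We show that the data determine $b$ up to the natural gauge on the set of values reached by the solutions, and everywhere if $b$ is analytic in $u$. The main step is uniqueness for bounded time-dependent potentials in the linear equation, in every dimension. It rests on a Carleman estimate for a kernel that solves a different parabolic equation in each of its two variables.
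\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Suppose that a body can be heated, and the resulting flux recorded, only on a small piece of its boundary. Do these measurements determine the reaction taking place inside? We prove that they do, up to an unavoidable gauge, whatever the piece and whatever the smooth diffusion coefficients.

Let $T>0$ and let $\Omega\subset\R^n$, $n\geq1$, be a bounded connected open set with smooth boundary. Put $Q=(0,T)\times\Omega$ and $\Sigma=(0,T)\times\pd\Omega$. We are given a positive function $\rho$ and a symmetric positive definite matrix field $a=(a_{ik})$, both smooth on $\overline Q$. With $\mathcal A(t)=-\sum_{i,k}\pd_{x_i}a_{ik}\pd_{x_k}$, we consider
\begin{equation}\label{eq1}
\begin{cases}
\rho\,\pd_tu+\mathcal A(t)u+b(t,x,u)=0&\text{in }Q,\\
u=f_0+f&\text{on }\Sigma,\\
u(0,\cdot)=0&\text{in }\Omega.
\end{cases}
\end{equation}
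Here $f_0$ is a fixed background value. The input $f$ is supported in $(0,T)\times\Gamma$, where $\Gamma\subset\pd\Omega$ is any nonempty open set. The local Dirichlet-to-Neumann (DN) map is
\[
\mathcal N_b^\Gamma:f\longmapsto\pd_{\nu(a)}u|_{(0,T)\times\Gamma},\qquad \pd_{\nu(a)}u=\sum_{i,k}a_{ik}\nu_i\,\pd_{x_k}u,
\]
with $\nu$ the outward unit normal. In models of combustion or population growth, $b$ is the law one would like to identify.

The problem has an obstruction, noticed for elliptic equations by Sun \cite{Su}. Adding to every solution one function $\varphi$ that is invisible from $\Gamma$ changes the equation but not the data.

\begin{definition}\label{gauge}
A \emph{gauge} is a function $\varphi$ in the space $\mathcal W$ of Section~\ref{prelim} such that $\rho\,\pd_t\varphi+\mathcal A(t)\varphi$ is continuous on $\overline Q$ and
\[
\varphi(0,\cdot)=0,\qquad\varphi|_\Sigma=0,\qquad\pd_{\nu(a)}\varphi|_{(0,T)\times\Gamma}=0.
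\]
It acts by $S_\varphi b(t,x,\mu)=b(t,x,\mu+\varphi(t,x))+\rho\,\pd_t\varphi+\mathcal A(t)\varphi$.
\end{definition}

Following Kian, Liimatainen and Lin \cite{KLL}, we ask two questions.
\begin{itemize}
\item \textbf{Inverse problem (IP1):} Does $\mathcal N_b^\Gamma$ determine $b$ up to a gauge?
\item \textbf{Inverse problem (IP2):} For which nonlinearities does it determine $b$ itself?
\end{itemize}

The recovery of time-dependent potentials and of semilinear terms goes back to Isakov \cite{Is1,Is2}, and was developed in \cite{CK,KU}. Using the special solutions of Feizmohammadi \cite{Fe}, Theorem~2.1 of \cite{KLL} answers (IP1) when $\Gamma=\pd\Omega$, $b$ is analytic in $\mu$, and each metric $\rho(t,\cdot)a(t,\cdot)^{-1}$ is simple on a larger domain. Theorem~2.2 of \cite{KLL} treats the Euclidean heat operator for $n\geq3$. There the flux is measured near the part of $\pd\Omega$ illuminated from an exterior point, and the inputs act on the whole boundary.

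Later work has widened both settings. Buisson \cite{Bu} covers $n=2$ and convection terms for the same Euclidean partial data. Time-dependent coefficients have been recovered on admissible manifolds \cite{MPV} and on conformally transversally anisotropic manifolds with an injective ray transform \cite{LP,ZDJ}. For arbitrary $\Gamma$, Feizmohammadi, Kian and Uhlmann \cite{FKU} proved injectivity of the linearized DN map of the Euclidean heat equation, and uniqueness for a class of reaction terms. To our knowledge, uniqueness of a general potential $q(t,x)$ has remained open in two basic cases: for general $a$ with $\Gamma=\pd\Omega$, and for the Euclidean heat operator with arbitrary $\Gamma$. Both are settled here.

\section{Main results}

\subsection{Preliminary properties}\label{prelim}
Coefficients and solutions are real valued. We call $b$ \emph{admissible} if $b$ and $\pd_\mu b$ are continuous on $\overline Q\times\R$. Solutions of \eqref{eq1} are sought in
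\[
\mathcal W=W^{1,n+3}(0,T;L^{n+3}(\Omega))\cap L^{n+3}(0,T;W^{2,n+3}(\Omega)).
\]
Elements of $\mathcal W$ and their spatial gradients are continuous on $\overline Q$. For $0<\epsilon_0\leq\infty$ we put
\[
\mathcal K_\Gamma=C_0^\infty((0,T)\times\Gamma),\qquad\mathbb B(\epsilon_0)=\{f\in\mathcal K_\Gamma:\norm{f}_{C^3}<\epsilon_0\}.
\]
If \eqref{eq1} is solvable for $f=0$, then by Proposition~\ref{forward} it is uniquely solvable for $f$ in some $\mathbb B(\epsilon_0)$. For $q\in L^\infty(Q)$ we denote by $\Lambda_q^\Gamma$ the DN map on $\mathcal K_\Gamma$ corresponding to $b=q\mu$ and $f_0=0$.

\subsection{Resolution of (IP1)}

\begin{Thm}\label{t1}
Let $b_1,b_2$ be admissible. Suppose that, for every $f\in\mathbb B(\epsilon_0)$ and $j=1,2$, problem \eqref{eq1} with $b=b_j$ has a solution $u_{j,f}\in\mathcal W$. Then
\begin{equation}\label{data}
\mathcal N_{b_1}^\Gamma(f)=\mathcal N_{b_2}^\Gamma(f),\qquad f\in\mathbb B(\epsilon_0),
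\end{equation}
holds if and only if there is a gauge $\varphi$ such that $b_1=S_\varphi b_2$ on the reachable set
\[
\mathcal R=\{(t,x,u_{1,f}(t,x)):(t,x)\in Q,\ f\in\mathbb B(\epsilon_0)\}.
\]
The set $\mathcal R$ is a neighborhood in $Q\times\R$ of the graph of $u_{1,0}$. Moreover, \eqref{data} implies $b_1=S_\varphi b_2$ on all of $Q\times\R$ in each of the following cases:
\begin{enumerate}
\item[(i)] $b_1(t,x,\cdot)$ and $b_2(t,x,\cdot)$ are real analytic for every $(t,x)\in Q$;
\item[(ii)] $\epsilon_0=\infty$ and $\pd_\mu b_1$ is bounded.
\end{enumerate}
\end{Thm}

We deduce this from the following linear result, whose proof takes up most of the article.

\begin{Thm}\label{t2}
Let $q_1,q_2\in L^\infty(Q)$. If $\Lambda_{q_1}^\Gamma=\Lambda_{q_2}^\Gamma$, then $q_1=q_2$.
\end{Thm}

\subsection{Breaking the gauge in the sense of (IP2)}
Criteria of the kind found in \cite{KLL,LL} now apply in any geometry and from any patch. We record two of them.

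\begin{corollary}\label{c1}
Assume \eqref{data} and one of the conditions \emph{(i)}, \emph{(ii)}. Then $b_1=b_2$ in each of the following cases:
\begin{enumerate}
\item[(a)] $b_1(t,x,\mu_*(t,x))=b_2(t,x,\mu_*(t,x))$ on $Q$ for some $\mu_*\in C(\overline Q)$;
\item[(b)] $b_j=\sum_{k=0}^Nb_{j,k}(t,x)\mu^k$ with $N\geq2$, $b_{1,N-1}=b_{2,N-1}$, and $b_{1,N}\neq0$ on a dense subset of $Q$.
\end{enumerate}
\end{corollary}

For example, the local DN map of $\rho\,\pd_tu+\mathcal A(t)u+u^2=F$ determines the continuous source $F(t,x)$.

\subsection{Comments about the results}
Case (i) of Theorem~\ref{t1} contains Theorems~2.1 and~2.2 of \cite{KLL}. It removes the simplicity assumption, restricts inputs and measurements to an arbitrary patch, and holds in every dimension. Without analyticity, Theorem~\ref{t1} describes exactly what the data determine. The proofs also apply when $\overline\Omega$ is a compact connected manifold with boundary, with $dx$ a fixed smooth density: Sections~\ref{sfor}--\ref{slin} carry over verbatim, and Section~\ref{sloc} takes place in one chart. The coefficients $a$ and $\rho$ are assumed known, and we prove no stability estimate.

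The closest earlier work in method is the recent solution of the smooth elliptic Calder\'on problem by OpenAI \cite{OA}, together with the result of Chen, Jiang, Liu and Tao \cite{CJLT} for smooth potentials. Both concern dimension $n\geq3$. We take our overall plan from them: attach an exterior cap, continue equality of the coefficients across a hypersurface by means of a mixed Green kernel, and study that kernel at shrinking distance from the diagonal. Our construction of the kernel adapts their extension from a cross, which has antecedents in \cite{Ze}. No theorem of those papers is used.

The analysis near the diagonal is different. They estimate a flux on small spheres by spherical harmonics. We prove a joint Carleman estimate for the two parabolic equations, with weights that are Gaussian in $x-y$ (Proposition~\ref{weighted}). This estimate tolerates bounded time-dependent potentials and works in every dimension. The passage from Theorem~\ref{t2} to Theorem~\ref{t1} is Isakov's first order linearization \cite{Is2}; see \cite{Su,JNS} for elliptic versions with a gauge.

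\subsection{Outline of the paper}
Section~\ref{sfor} treats the forward problem, and Section~\ref{snon} derives Theorem~\ref{t1} from Theorem~\ref{t2}. Section~\ref{slin} reduces Theorem~\ref{t2} to a local statement, which is proved in Section~\ref{sloc}. Section~\ref{sbreak} contains the proof of Corollary~\ref{c1}. A general Carleman estimate is proved in the appendix.

\section{The forward problem and first order linearization}\label{sfor}

\begin{prop}\label{forward}
Let $b$ be admissible. Problem \eqref{eq1} has at most one solution $u_f\in\mathcal W$. The set of $f\in\mathcal K_\Gamma$ for which it has one is open for the $C^3$ norm. For $f$ in this set and $\tilde f\in\mathcal K_\Gamma$, the map $s\mapsto u_{f+s\tilde f}\in\mathcal W$ is $C^1$ near $0$, and its derivative $v$ at $0$ solves
\begin{equation}\label{linearized}
\rho\,\pd_tv+\mathcal A(t)v+\pd_\mu b(t,x,u_f)v=0,\qquad v|_\Sigma=\tilde f,\qquad v(0,\cdot)=0.
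\end{equation}
\end{prop}

\begin{proof}
The difference of two solutions solves a linear equation with a bounded potential and zero data, so it vanishes. The map $u\mapsto b(\cdot,u)$ is $C^1$ from $\mathcal W$ to $L^{n+3}(Q)$. For bounded $q$, the operator $\rho\,\pd_t+\mathcal A(t)+q$ is an isomorphism onto $L^{n+3}(Q)$ from the subspace of $\mathcal W$ with zero initial and lateral values \cite[Chapter IV, Theorem 9.1]{LSU}. Extend the inputs into $Q$ by a linear operator that is bounded in $C^3$ and preserves vanishing at $t=0$, and apply the implicit function theorem.
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{snon}

In this section we take Theorem~\ref{t2} for granted.

\smallskip\noindent\textbf{Step 1. The gauge.}
Assume \eqref{data} and put $q_{j,f}=\pd_\mu b_j(\cdot,u_{j,f})$. Differentiating \eqref{data} gives $\Lambda^\Gamma_{q_{1,f}}=\Lambda^\Gamma_{q_{2,f}}$, so $q_{1,f}=q_{2,f}$ for every $f\in\mathbb B(\epsilon_0)$. Hence, for $0\leq s\leq1$, the functions $\pd_su_{1,sf}$ and $\pd_su_{2,sf}$ solve the same problem \eqref{linearized} and coincide. Integrating in $s$, we find $u_{2,f}=u_{1,f}+\varphi$ with $\varphi=u_{2,0}-u_{1,0}$. Subtracting the two equations gives
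\[
\rho\,\pd_t\varphi+\mathcal A(t)\varphi=b_1(\cdot,u_{1,f})-b_2(\cdot,u_{1,f}+\varphi).
\]
The right side is continuous. Together with \eqref{data} for $f=0$, this shows that $\varphi$ is a gauge and that $b_1=S_\varphi b_2$ on $\mathcal R$.

Conversely, if $b_1=S_\varphi b_2$ on $\mathcal R$ for some gauge $\varphi$, then $u_{1,f}+\varphi$ solves \eqref{eq1} with $b=b_2$. This gives \eqref{data}.

\smallskip\noindent\textbf{Step 2. The reachable set.}
Fix $(t,x)\in Q$ and a nonnegative $f\in\mathcal K_\Gamma$ that does not vanish identically before time $t$. Let $v_C$ solve \eqref{linearized} with boundary value $f$ and with the potential replaced by a constant $C$. The strong maximum principle gives $v_C(t,x)>0$. By comparison, $\pd_su_{1,sf}\geq v_C$ whenever $|q_{1,sf}|\leq C$.

Thus $u_{1,-sf}<u_{1,0}<u_{1,sf}$ at $(t,x)$ for small $s>0$. By continuity and the intermediate value theorem, $\mathcal R$ contains a neighborhood of $(t,x,u_{1,0}(t,x))$. Case (i) follows by analytic continuation in $\mu$. In case (ii) one constant $C$ serves for all $s$. Then $s\mapsto u_{1,sf}(t,x)$ maps $\R$ onto $\R$, and $\mathcal R=Q\times\R$. \qed

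\section{Proof of Theorem \ref{t2}}\label{slin}

\subsection{Green kernels in a larger domain}
Push $\pd\Omega$ slightly outward over a set $\Gamma'\Subset\Gamma$. This gives a smooth bounded connected domain $\Omega'\supset\Omega$ with $\pd\Omega\setminus\Gamma'\subset\pd\Omega'$ and $D=\Omega'\setminus\overline\Omega\neq\emptyset$. Extend $a$ and $\rho$ smoothly, keeping them positive, and extend $q_j$ by zero. After dividing by $\rho$ and renaming $q_j/\rho$ as $q_j$, the operators become
\[
P_j=\pd_t-\sum_{i,k}g^{ik}\pd_{x_i}\pd_{x_k}+\beta\cdot\nabla+q_j,
\]
with $g=(g^{ik})$ and $\beta$ smooth and independent of $j$. Let $P_j^\tr$ be the formal transpose. We write $\norm{\cdot}_E$ for the norm of $L^2(E)$.

We use two standard facts about $L^2_{\rm loc}$ solutions of $P_ju=0$ or $P_j^\tr u=0$.
\begin{itemize}
\item \emph{Interior estimates} \cite[Chapters III and IV]{LSU}. The solution is continuous. Its $L^2$ norm on a parabolic cylinder controls, on a smaller one, its supremum and the $L^2$ norms of $\pd_tu$ and $\pd_x^2u$. The constants obey parabolic scaling.
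\item \emph{Unique continuation} \cite[Theorem 1.1]{SS}. If a solution in an open set $V$ vanishes near $(t,x)$, then it vanishes near $(t,x')$ for every $x'$ in the connected component of $x$ in the slice of $V$ at time $t$.
\end{itemize}

Let $G_j(t,x;s,y)$, $t>s$, be the Dirichlet Green kernel of $P_j$ in $(0,T)\times\Omega'$. It solves $P_jG_j=0$ in $(t,x)$ and $P_j^\tr G_j=0$ in $(s,y)$. The maximum principle for $P_j^\tr$ gives, uniformly in $y$,
\begin{equation}\label{initial}
\int G_j(t,x;s,y)\chi(x)\,dx=\chi(y)+O(t-s),\qquad\chi\in C_0^\infty(\Omega').
\end{equation}

\begin{lem}\label{gauss}
If $g(t_1,x_1)=\mathrm{Id}$ at a point of $(0,T)\times\Omega'$, then for $(t,x)$ and $(s,y)$ near that point
\begin{equation}\label{G}
|G_j(t,x;s,y)|\leq C(t-s)^{-n/2}\exp\Big(-\frac{|x-y|^2}{5(t-s)}\Big).
\end{equation}
\end{lem}

\begin{proof}
We use the method of Davies \cite{Da}. Choose $\delta$ so that $g\leq1.01\,\mathrm{Id}$ for $|t-t_1|<\delta$, $|x-x_1|<4\delta$. For $x,y\in B(x_1,\delta)$ put $\omega=\min(|\cdot-y|,2\delta)$. Solutions of $P_ju=0$ with zero lateral values satisfy
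\[
\tfrac12\tfrac d{dt}\norm{e^{\tau\omega}u}_{\Omega'}^2\leq(1.02\,\tau^2+C)\norm{e^{\tau\omega}u}_{\Omega'}^2,\qquad\tau\geq0.
\]
For $s\leq s'<t'\leq t$, the evolution from $s'$ to $t'$ therefore maps $L^2(B(y,\sqrt{t-s}))$ to $L^2(B(x,\sqrt{t-s}))$ with norm at most
\[
C\exp\big(1.02\,\tau^2(t-s)-\tau|x-y|+2\tau\sqrt{t-s}\big).
\]
Take $\tau=|x-y|/(2(t-s))$. Then apply the interior estimate at scale $\sqrt{t-s}$, first in $(t,x)$ and then in $(s,y)$.
\end{proof}

\begin{lem}\label{cap}
If $\Lambda_{q_1}^\Gamma=\Lambda_{q_2}^\Gamma$, then $G_1=G_2$ for $x,y\in D$.
\end{lem}

\begin{proof}
Let $F\in C_0^\infty((0,T)\times D)$, and let $u_j$ solve $P_ju_j=F$ in $(0,T)\times\Omega'$ with zero initial and lateral values. These functions belong to $H^1_tL^2_x\cap L^2_tH^2_x$. Let $\tilde u$ solve $P_2\tilde u=0$ in $Q$ with the same initial and lateral values as $u_1|_Q$.

Choose a smooth $\chi(x)$ equal to $1$ near $\overline{\Gamma'}$, with $\operatorname{supp}\chi\cap\pd\Omega\subset\Gamma$. Then $u_1=\chi u_1$ on $\Sigma$. Approximate $u_1$ in the above space by smooth functions vanishing near $t=0$, and multiply them by $\chi$. By causality, the hypothesis applies to the resulting lateral values. Passing to the limit gives $\pd_{\nu(a)}u_1=\pd_{\nu(a)}\tilde u$ on $(0,T)\times\Gamma$.

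Thus $v=u_1-\tilde u$, extended by zero to $D$, belongs to $H^1_tL^2_x\cap L^2_tH^2_x$ on $(0,T)\times\Omega'$. The function $u_1-v$ solves the problem defining $u_2$. Hence $u_1=u_2$ in $(0,T)\times D$ for every $F$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{t2}}
The following proposition is proved in Section~\ref{sloc}.

\begin{prop}\label{local}
Let $\phi$ be smooth near $(t_1,x_1)\in(0,T)\times\Omega'$, with $\nabla_x\phi(t_1,x_1)\neq0$, and let $V=\{\phi<\phi(t_1,x_1)\}$. If $q_1=q_2$ in $V$ and $G_1=G_2$ for $(t,x),(s,y)\in V$, then $q_1=q_2$ near $(t_1,x_1)$.
\end{prop}

Let $S$ be the essential support of $q_1-q_2$ in $(0,T)\times\Omega'$, and suppose that $(t_*,x_*)\in S$. Since $\Omega'$ is connected, there is a smooth embedding $\Theta$ of the closed unit ball into $\Omega'$ such that $\Theta(0)\in D$ and $x_*$ is interior to the image. With $0<\delta<\min(t_*,T-t_*)$, put
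\[
\phi(t,x)=|\Theta^{-1}(x)|^2+\delta^{-2}(t-t_*)^2.
\]
The minimum of $\phi$ on $S$ is less than $1$ and is attained at some $(t_1,x_1)$. Since $x_1\notin D$, we have $\nabla_x\phi(t_1,x_1)\neq0$.

The set $V=\{\phi<\phi(t_1,x_1)\}$ does not meet $S$, and each of its nonempty time slices is connected and meets $D$. By Lemma~\ref{cap} and unique continuation in $(t,x)$, we have $G_1=G_2$ for $(t,x)\in V$ and $y\in D$. Unique continuation in $(s,y)$ extends this to $V\times V$. Proposition~\ref{local} now contradicts $(t_1,x_1)\in S$. \qed

\section{Proof of Proposition \ref{local}}\label{sloc}

We construct a kernel $H$ that solves the equation of $P_2$ in $(t,x)$ and that of $P_1^\tr$ in $(s,y)$. At first we only know that $|H|\leq Ce^{C/(t-s)}$. We improve this to a polynomial bound, and then show that $H-G_2$ is negligible as $t-s\to0$. This forces $q_1=q_2$.

\subsection{Rescaling and a Carleman estimate}
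After a linear change of $x$, we may assume that $g(t_1,x_1)=\mathrm{Id}$ and that $\nabla_x\phi(t_1,x_1)$ is a positive multiple of $e_n$. Write $x=(x',x_n)$. For small $\lambda>0$, pull back by
\[
(t,x)\mapsto\big(t_1+\lambda^2t,\ x_1+\lambda(x-e_n/4)\big),\qquad(t,x)\in\mathcal B=\{|t|<\lambda^{-1/3},\ |x|<\lambda^{-1/3}\}.
\]
We multiply the operators by $\lambda^2$ and the kernels by $\lambda^n$, and keep their names. The bound \eqref{G} persists. Moreover:
\begin{enumerate}
\item[(A)] as $\lambda\to0$, the functions $q_j$, $g-\mathrm{Id}$, $\beta$, and every derivative of $g$ and $\beta$, tend to zero uniformly on $\mathcal B$;
\item[(B)] for small $\lambda$, we have $q_1=q_2$ where $x_n<0$, and $G_1=G_2$ where $x_n,y_n<0$.
\end{enumerate}
Indeed, $(\phi-\phi(t_1,x_1))/\lambda=c(x_n-\frac14)+O(\lambda^{1/3})$ on $\mathcal B$ with $c>0$, which gives (B). We must show that $q_1=q_2$ near $(0,e_n/4)$.

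The next lemma is a version of H\"ormander's bracket condition for overdetermined systems, cf.\ \cite{Ho}. It is proved in the appendix.

\begin{lem}\label{carl}
Let $m\in\{1,2\}$, let $O\subset\R^m_{\mathbf t}\times\R^N_{\mathbf x}$ be open and bounded, and let $K\subset O$ be compact. For $1\leq j\leq m$ let $p_j(\zeta)=\zeta_{t_j}-B_j(\zeta_{\mathbf x})$, where the $B_j$ are real quadratic forms and $B_m\geq0$ on $\R^N$. Let $h=h_k\to0^+$, let $\psi_k\to\psi$ in $C^\infty(O;\R)$, and let
\[
\mathcal P_{j,k}=p_j(h\pd)+\sum_{|\alpha|\leq2}c_{j,\alpha,k}\,(h\pd_{\mathbf x})^\alpha,\qquad c_{j,\alpha,k}\to0\ \text{ in }C^\infty(O;\R).
\]
Assume that, at every point of $O$ and for every $\xi\in\R^N$:
\begin{enumerate}
\item[(H1)] if $\xi\neq0$ and $B_m(\xi)=0$, then $\psi''_{\mathbf{xx}}(\nabla B_1(\xi),\nabla B_1(\xi))<0$;
\item[(H2)] if $\zeta=d\psi+i(0,\xi)$ satisfies $\re p_m(\zeta)=0$, then $\psi''(X,\overline X)<0$ for some $X$ in the complex span of the vectors $\nabla p_j(\zeta)$.
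\end{enumerate}
Then there is $C$ such that, for all large $k$ and all $U$ with $U,\pd_{\mathbf t}U,\pd^2_{\mathbf x}U\in L^2_{\rm loc}(O)$,
\begin{equation}\label{carlest}
\norm{e^{-\psi_k/h}U}_K\leq Ch^{1/2}\norm{e^{-\psi_k/h}U}_O+Ch^{-1/2}\sum_j\norm{e^{-\psi_k/h}\mathcal P_{j,k}U}_O.
\end{equation}
\end{lem}

A term bounded by $Ch^2|U|$ may be added to $\mathcal P_{j,k}U$ without affecting \eqref{carlest}. The potentials will only enter in this way.

\subsection{Construction of the mixed kernel}
For $o\in\R^{n-1}\times\{-200\}$, let $V_o\subset W_o\subset B_o$ be the open balls with center $o$ and radii $200$, $210$, $600$. Note that $V_o\subset\{x_n<0\}$. For an interval $I$, let $\widehat I$ be the concentric interval of half the length.

\begin{lem}\label{three}
There is $C$ such that the following holds for all small $\lambda$. If $|I|\leq1$, $I\times B_o\subset\mathcal B$, and $u\in L^2(I\times B_o)$ solves $P_ju=0$ or $P_j^\tr u=0$, then
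\[
\norm{u}_{\widehat I\times W_o}\leq C\big(e^\tau\norm{u}_{I\times V_o}+e^{-4\tau}\norm{u}_{I\times B_o}\big),\qquad\tau\geq C/|I|.
\]
\end{lem}

\begin{proof}
By time reversal it suffices to treat $P_j$. For $t_0\in\widehat I$ and $h\leq|I|/8$, put $t=t_0+h\hat t$ and $\varrho=|x-o|/200$. We apply Lemma~\ref{carl} to $h^2P_j$, with $m=1$, $B_1(\xi)=|\xi|^2$, and
\[
\psi=A(\hat t^{\,2}-1/\varrho),\quad O=\{|\hat t|<2,\ 0.99<\varrho<3\},\quad K=\{|\hat t|\leq1,\ 1\leq\varrho\leq2\}.
\]
Condition (H1) is void. If $\re p_1(\zeta)=0$, then $|\xi|^2\leq|\nabla_x\psi|^2+4A$, and $X=\nabla p_1(\zeta)$ satisfies
\[
\psi''(X,\overline X)\leq2A+\frac{4|\nabla_x\psi|}{|x-o|}\big(|\xi|^2-2|\nabla_x\psi|^2\big).
\]
Since $|\nabla_x\psi|$ is comparable to $A$, this is negative once $A$ is a large enough constant.

By (A), Lemma~\ref{carl} applies along any sequence with $h,\lambda\to0$ and arbitrary $t_0$ and $o$. So, for $h$ and $\lambda$ below fixed thresholds, $\norm{e^{-\psi/h}u}_K\leq\frac12\norm{e^{-\psi/h}u}_O$, and hence
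\[
\norm{e^{-\psi/h}u}_K\leq\norm{e^{-\psi/h}u}_{O\setminus K}.
\]
On $O\setminus K$ we have $\psi\geq-1.02A$ where $\varrho<1$, and $\psi\geq-A/2$ elsewhere. On $\{|\hat t|\leq0.1,\ 1\leq\varrho\leq1.05\}$ we have $\psi\leq-0.94A$. With $\tau=A/(10h)$, this gives the stated inequality with the time interval $|t-t_0|\leq h/10$ on the left and $|t-t_0|<2h$ on the right. Sum the squares over a maximal $h/10$-separated set of points $t_0\in\widehat I$.
\end{proof}

From now on $P_2$ acts in $(t,x)$ and $P_1^\tr$ acts in $(s,y)$.

\begin{prop}\label{mixed}
There is $C_0\geq1$, independent of $\lambda$, such that for all small $\lambda$ there is a continuous function $H$ on
\[
\{(t,x),(s,y)\in\tfrac12\mathcal B:\ 0<t-s<1,\ x_n+y_n<6\}
\]
with the following properties:
\begin{gather}
P_2H=P_1^\tr H=0,\qquad H=G_1\ \text{ if }x_n<0,\qquad H=G_2\ \text{ if }y_n<0,\label{Heq}\\
|H(t,x;s,y)|\leq C\exp\Big(\frac{C_0-|x-y|^2/6}{t-s}\Big).\label{Hbound}
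\end{gather}
\end{prop}

\begin{proof}
\textbf{Step 1. Extension on a patch.}
Fix centers $o,o'$ and open intervals $I,I'$ of the same length, with $\sup I'<\inf I$. Let $\mathcal H$ be the Hilbert space of solutions of $P_2u=0$ in $L^2(I\times B_o)$. The restriction $\mathsf R:\mathcal H\to L^2(I\times V_o)$ is injective and has norm at most $1$. For $i\geq0$, let $\mathcal H_i$ be the spectral subspace of $\mathsf R^*\mathsf R$ for the interval $(e^{-2i-2},e^{-2i}]$. The spaces $\mathcal E_i=\mathsf R\mathcal H_i$ are closed and mutually orthogonal, and their Hilbert sum is the closure of the range of $\mathsf R$. Lemma~\ref{three} with $\tau=C/|I|+i/5$ gives
\begin{equation}\label{block}
\norm{u}_{\widehat I\times W_o}\leq Ce^{C/|I|+i/5}\norm{\mathsf Ru},\qquad u\in\mathcal H_i.
\end{equation}
Define $\mathcal H'$, $\mathcal H'_k$ and $\mathcal E'_k$ in the same way from $P_1^\tr$, $I'$ and $o'$.

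In terms of Hilbert tensor products,
\[
G_2\in\mathcal H\otimes L^2(I'\times V_{o'}),\qquad G_1\in L^2(I\times V_o)\otimes\mathcal H'.
\]
Let $A$ be the sum of these two norms. By (B), the two kernels have the same restriction $G$ to $(I\times V_o)\times(I'\times V_{o'})$. Therefore $G=\sum G_{ik}$ with $G_{ik}\in\mathcal E_i\otimes\mathcal E'_k$, and
\[
\norm{G_{ik}}\leq A\min(e^{-i},e^{-k})\leq Ae^{-(i+k)/2}.
\]
Let $H_{ik}\in\mathcal H_i\otimes\mathcal H'_k$ be the element whose restriction is $G_{ik}$. By \eqref{block}, its $L^2$ norm on the patch $(\widehat I\times W_o)\times(\widehat{I'}\times W_{o'})$ is at most $CAe^{C/|I|}e^{-3(i+k)/10}$. Hence $H=\sum H_{ik}$ converges on the patch, solves both equations, extends $G$, and has norm at most $CAe^{C/|I|}$. It is continuous by the interior estimates in each variable.

\smallskip\noindent\textbf{Step 2. Gluing.}
Unique continuation in $(s,y)$ gives $H=G_1$ on the patch when $x\in V_o$. The set $W_o\cap\{x_n<0\}$ is convex, and $P_1=P_2$ there. So unique continuation in $(t,x)$ gives $H=G_1$ whenever $x_n<0$. Likewise $H=G_2$ whenever $y_n<0$.

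A nonempty intersection $W_o\cap W_{\tilde o}$ is convex and contains $(o+\tilde o)/2$, which lies in $\{x_n<0\}$. By unique continuation in $(t,x)$, the extensions on two patches therefore agree on their overlap. Together with $G_1$ on $\{x_n<0\}$ and $G_2$ on $\{y_n<0\}$, they define one function $H$.

\smallskip\noindent\textbf{Step 3. The bound.}
If $x_n<0$ or $y_n<0$, then \eqref{Hbound} follows from \eqref{G}. Otherwise $0\leq x_n,y_n<6$. Take $o=(x',-200)$, $o'=(y',-200)$, and intervals $I,I'$ of length $(t-s)/10$ centered at $t$ and $s$. The point lies in the resulting patch, and \eqref{G} gives $A\leq C\exp((C-|x-y|^2/6)/(t-s))$. The interior estimates turn the $L^2$ bound of Step~1 into \eqref{Hbound}, at the cost of a power of $t-s$ that is absorbed in $C_0$.
\end{proof}

The interior estimates also show that the first derivatives in $(t,s)$ and the second derivatives in $(x,y)$ of $H$ and $G_j$ are locally square integrable. The mixed derivatives $\pd_x\pd_y$ are controlled by the pure ones.

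\subsection{Weighted estimates near the diagonal}
Introduce the variables $(\theta,\sigma,z,w)$ by
\[
t=\theta+\sigma,\qquad s=\theta-\sigma,\qquad x=z+w,\qquad y=z-w.
\]
Then \eqref{Hbound} and \eqref{G} give
\begin{equation}\label{bounds}
|H|\leq Ce^{(C_0-|w|^2/3)/\sigma},\qquad|G_j|\leq C\sigma^{-n/2}e^{-2|w|^2/(5\sigma)}.
\end{equation}
Put $L=P_2-P_1^\tr$, $M=P_2+P_1^\tr$, and $g_\pm=g(\theta\pm\sigma,z\pm w)$. For a matrix $e$ write $e(\pd_z,\pd_w)=\sum e^{ik}\pd_{z_i}\pd_{w_k}$, and similarly for the other pairs. Up to terms of order at most one in $(z,w)$,
\begin{equation}\label{LM}
\begin{aligned}
L&=\pd_\theta-\tfrac12(g_++g_-)(\pd_z,\pd_w)-\tfrac14(g_+-g_-)\big[(\pd_z,\pd_z)+(\pd_w,\pd_w)\big],\\
M&=\pd_\sigma-\tfrac14(g_++g_-)\big[(\pd_z,\pd_z)+(\pd_w,\pd_w)\big]-\tfrac12(g_+-g_-)(\pd_z,\pd_w).
\end{aligned}
\end{equation}

Set $\gamma_0=7\sqrt{C_0}$, $R_0=\sqrt{12(C_0+1)}$, and
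\begin{gather*}
d=d(\theta,z)=z_n-1+\lambda^{1/2}(\theta^2+|z'|^2),\\
\mathcal D=\{0<\sigma<\tfrac12,\ z_n>-2,\ d<2,\ |w|<2R_0\},\\
\mathcal D_0=\{0<\sigma<\tfrac14,\ z_n>-1,\ d<1,\ |w|<R_0\}.
\end{gather*}
On $\mathcal D$ we have $d>-3$, $z_n<3$ and $|\theta|,|z'|\leq3\lambda^{-1/4}$. So $H$ is defined on $\mathcal D$ for small $\lambda$. Note that $\nabla_{\theta,z'}d=O(\lambda^{1/6})$ on $\mathcal B$.

We use weights $\Psi=\Phi-|w|^2/(4\sigma)$ of two types. Each comes with a length scale $Z$ and a local semiclassical parameter $h$. The parameter $J\geq1$ only serves to make certain integrals finite, and will tend to infinity.

\smallskip\noindent\emph{Type I.} For $0<\varepsilon\leq1$,
\[
Z=\sqrt{d^2+\varepsilon},\quad r_\varepsilon=\gamma_0(Z+d),\quad\tau=\frac{r_\varepsilon^2}\sigma,\quad\Phi=\tau+\frac{\tau^2}{\tau+J},\quad h=\frac1\tau.
\]
\emph{Type II.} For $\kappa\geq n$ and $d_*\in[-1,0]$,
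\[
Z=1,\quad\Phi=\Big(\frac{n-3}4+\kappa(d-d_*)\Big)\log\frac1\sigma+4\kappa\log\Big(1+\frac1{J\sigma}\Big),\quad h=\frac1{\kappa\log(1/\sigma)}.
\]
In both cases put $R=\sqrt{\sigma/h}$. For small $\delta>0$, call $p\in\mathcal D_0$ \emph{$\delta$-regular} if $h(p)\leq\delta$ (type I), or if $\kappa h(p)\leq\delta$ and $R(p)\leq1$ (type II). At such a point $Z\leq3$ and $R\leq2\gamma_0Z$.

Let $B_\varrho(p)$ be the box centered at $p$ whose half-sides in the directions $\theta$, $\sigma$, $z_i$, $w_i$ are
\[
\varrho hRZ,\qquad\varrho\sigma,\qquad\varrho Z,\qquad\varrho R,
\]
all evaluated at $p$. Fix $\varrho=1/(100n\gamma_0)$. For small $\delta$ and $\lambda$, the box $B_{2\varrho}(p)$ lies in $\mathcal D$, and $|d-d(p)|\leq Z(p)/25$ on it. For type I we have $|\pd_dZ|\leq1$ and $\pd_d\log r_\varepsilon=1/Z$. Hence, for both types, $\sigma,Z,h,R$ are comparable on this box to their values at $p$, and
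\begin{equation}\label{der}
|\pd_\sigma\Phi|\leq\frac C{h\sigma}=\frac{CR^2}{\sigma^2},\qquad|\nabla_z\Phi|\leq\frac C{hZ}\leq\frac{CR}\sigma.
\end{equation}
These constants depend only on $n$ and $\gamma_0$. For a set $\mathcal G$ of regular points, put $\mathcal G^+=\bigcup_{p\in\mathcal G}B_{2\varrho}(p)$.

\begin{prop}\label{weighted}
There is $\delta>0$ such that the following holds for $\lambda\leq\delta$ and for every weight of type I or II. Let $\mathcal G$ be a measurable set of $\delta$-regular points. Let $U$ have the regularity of $H$ and satisfy $P_2U=0$ and $P_1^\tr U=F$ in $\mathcal D$. Then
\begin{equation}\label{west}
\int_{\mathcal G}e^{-2\Psi}U^2\leq\frac12\int_{\mathcal G^+}e^{-2\Psi}(U^2+\sigma F^2).
\end{equation}
\end{prop}

\begin{proof}
Boxes that meet have comparable sides. Choose a maximal family of points $p_i\in\mathcal G$ whose boxes $B_{c\varrho}(p_i)$ are disjoint, with $c$ a small constant. Then the boxes $B_\varrho(p_i)$ cover $\mathcal G$, and the boxes $B_{2\varrho}(p_i)$ have bounded overlap. So it suffices to show that, given $\eta>0$, there is $\delta$ such that
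\begin{equation}\label{box}
\int_{B_\varrho(p)}e^{-2\Psi}U^2\leq\eta\int_{B_{2\varrho}(p)}e^{-2\Psi}(U^2+\sigma F^2)
\end{equation}
for $\lambda\leq\delta$ and every $\delta$-regular $p$. In the rest of the proof, $h,R,Z$ are evaluated at $p$. We have $MU=F$ and $LU=-F$.

\smallskip\noindent\textbf{Step 1. The case $|w(p)|\geq AR$, with $A$ large.}
Let $\chi$ be a cutoff adapted to $B_{2\varrho}(p)$ and equal to $1$ on $B_\varrho(p)$. Put $v=e^{-\Psi}U$ and $\nabla=\nabla_{z,w}$. By (A), the second order part of $M$ is close to $-\frac12\Delta_{z,w}$. Multiplying $MU=F$ by $\chi^2e^{-2\Psi}U$ and integrating by parts gives
\[
\int\big(\pd_\sigma\Psi-\tfrac34|\nabla\Psi|^2-C\big)\chi^2v^2\leq C\int\big(|\pd_\sigma\chi|+|\nabla\chi|^2\big)v^2+\int\chi^2|v|e^{-\Psi}|F|.
\]
By \eqref{der}, the coefficient on the left is at least
\[
\frac{|w|^2}{16\sigma^2}-\frac{CR^2}{\sigma^2}\geq\frac{cA^2R^2}{\sigma^2}.
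\]
Since $R^2\geq\sigma(p)$ and $R\leq2\gamma_0Z$, we also have $|\pd_\sigma\chi|+|\nabla\chi|^2\leq CR^2/\sigma^2$. As $\sigma^4/R^4\leq C\sigma$, Young's inequality gives \eqref{box} with the constant $C/A^2$. Fix $A$ so that this is at most $\eta$.

\smallskip\noindent\textbf{Step 2. The case $|w(p)|\leq AR$: rescaling.}
Suppose that \eqref{box} fails along a sequence with $\delta,\lambda\to0$ and with weights of one type. Put
\[
\theta=\theta(p)+hRZ\hat\theta,\qquad\sigma=\sigma(p)\hat\sigma,\qquad z=z(p)+Z\hat z,\qquad w=R\hat w.
\]
Along a subsequence, $R/Z\to\gamma\in[0,2\gamma_0]$ and $w(p)/R$ converges. We can then choose a fixed compact box $K$ and a fixed open box $O\supset K$ that eventually lie between the rescaled $B_\varrho(p)$ and $B_{2\varrho}(p)$.

Apart from the potentials, the operators $h^2RZ\,L$ and $h^2R^2M$ have the form required in Lemma~\ref{carl}, with $\mathbf t=(\hat\theta,\hat\sigma)$, $\mathbf x=(\hat z,\hat w)$ and
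\[
p_1=\zeta_\theta-\zeta_z\cdot\zeta_w,\qquad p_2=\zeta_\sigma-\tfrac12\big(\zeta_w\cdot\zeta_w+\gamma^2\zeta_z\cdot\zeta_z\big).
\]
This follows from (A) and \eqref{LM}, because $R$, $Z$ and $R/Z$ are bounded. The only coefficient containing a possibly unbounded factor is $(Z/R)(g_+-g_-)$, which multiplies $h^2\pd_{\hat w}^2$ in the first operator. By Taylor's formula, $g_+-g_-$ is a linear combination of $\sigma$ and the $w_i$ whose coefficients tend to zero with all their derivatives. Since $\sigma/R=hR\hat\sigma$ and $w/R=\hat w$, this coefficient also tends to zero in $C^\infty(O)$.

Next, $(d-d(p))/Z\to\hat z_n$ in $C^\infty(O)$. Drop the hats and pass to a further subsequence. Up to additive constants, $h\Psi$ converges in $C^\infty(O)$ to
\begin{align*}
\psi&=E\big(\ell(z_n)-\log\sigma\big)-\frac{|w|^2}{4\sigma}&&\text{(type I)},\\
\psi&=z_n-\frac{|w|^2}{4\sigma}&&\text{(type II)}.
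\end{align*}
Here
\[
E(u)=e^u+\frac{e^{2u}}{e^u+J_0},\qquad\ell(z_n)=\int_0^{z_n}\frac{2\,du}{\sqrt{1+2d_0u+u^2}},
\]
with $J_0=\lim hJ\in[0,\infty]$ and $d_0=\lim d(p)/Z\in[-1,1]$. We will use only that
\begin{equation}\label{ell}
E'>0,\qquad\ell'>0,\qquad\ell''\leq\tfrac12(\ell')^2.
\end{equation}

\smallskip\noindent\textbf{Step 3. Verification of (H1) and (H2).}
If $B_2(\xi)=0$ and $\xi\neq0$, then $\xi_w=0$ and $\xi_z\neq0$. The vector $\nabla B_1(\xi)=(0,\xi_z)$ gives the value $-|\xi_z|^2/(2\sigma)<0$. This is (H1).

For (H2), note that the Hessian of $-|w|^2/(4\sigma)$ evaluated on $(X,\overline X)$ is
\[
-\frac1{2\sigma}\Big|X_w-\frac w\sigma X_\sigma\Big|^2.
\]
For type II, take $X=\nabla p_1(\zeta)$. Then $\psi''(X,\overline X)=-|\zeta_z|^2/(2\sigma)$, which is negative because $\re\zeta_{z_n}=1$.

For type I, put $\alpha=\zeta_{z_n}$ and $\omega=\zeta_{w_n}$. Then $\re\alpha=E'\ell'>0$ and $\re\omega=-w_n/(2\sigma)$. Take
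\[
X=(1+\gamma^2\sigma\ell'\alpha)\nabla p_1(\zeta)-\sigma\ell'\omega\,\nabla p_2(\zeta).
\]
Then $X_\sigma=-\sigma\ell'\omega$ and $X_{z_n}=-\omega$. So $X$ annihilates $\ell(z_n)-\log\sigma$, and $E''$ does not contribute to $\psi''(X,\overline X)$. Using $\omega+w_n/\sigma=-\overline\omega$, we find
\[
X_{w_n}-\frac{w_n}\sigma X_\sigma=-Y,\qquad Y=\alpha+\gamma^2\sigma\ell'\alpha^2+\vartheta,\qquad\vartheta=\sigma\ell'|\omega|^2\geq0.
\]
By \eqref{ell},
\[
\psi''(X,\overline X)\leq E'\big(\ell''+(\ell')^2\big)|\omega|^2-\frac{|Y|^2}{2\sigma}\leq\frac{3\vartheta\re\alpha-|Y|^2}{2\sigma}.
\]
On the other hand,
\[
|Y|\geq|\alpha|\re\frac Y\alpha\geq|\alpha|+\frac{\vartheta\re\alpha}{|\alpha|}.
\]
Thus $Y\neq0$ and $|Y|^2\geq4\vartheta\re\alpha$. It follows that $\psi''(X,\overline X)\leq-|Y|^2/(8\sigma)<0$.

Lemma~\ref{carl} now gives
\[
\norm{e^{-\Psi}U}_K\leq Ch^{1/2}\norm{e^{-\Psi}U}_O+Ch^{3/2}R\,\norm{e^{-\Psi}F}_O.
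\]
Since $h^{3/2}R=h\sqrt{\sigma(p)}$ and $h\to0$, this contradicts the failure of \eqref{box}.
\end{proof}

We now fix $\delta$ as in Proposition~\ref{weighted}, and a sufficiently small $\lambda\leq\delta$. Constants may depend on both.

\subsection{A polynomial bound}
Let $\mathcal D'=\mathcal D\cap\{d<-1/4\}$.

\begin{lem}\label{poly}
There is $m_0\geq n$ such that $\int_{\mathcal D'}\sigma^{m_0}e^{|w|^2/(2\sigma)}H^2<\infty$.
\end{lem}

\begin{proof}
Put
\[
\mathcal I(\varepsilon)=\int_{\mathcal D}e^{-2r_\varepsilon^2/\sigma}e^{|w|^2/(2\sigma)}H^2.
\]
Since $r_\varepsilon=\gamma_0\varepsilon/(Z-d)$, the quotient $r_\varepsilon/\varepsilon$ decreases with $\varepsilon$, and $r_\varepsilon\geq\gamma_0\varepsilon/7$ on $\mathcal D$. In particular $r_1^2\geq C_0$, so $\mathcal I(1)<\infty$ by \eqref{bounds}.

Suppose that $\mathcal I(\varepsilon)<\infty$, and put $\varepsilon'=3\varepsilon/4$. Then $r_\varepsilon^2\leq2r_{\varepsilon'}^2$. Use the type I weight with parameters $\varepsilon'$ and $J$. We have $\Phi\geq2\tau-J\geq r_\varepsilon^2/\sigma-J$, so $\int_{\mathcal D}e^{-2\Psi}H^2$ is finite. Let $\mathcal G$ be the set of all $\delta$-regular points. By \eqref{west} with $U=H$ and $F=0$,
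\[
\int_{\mathcal D}e^{-2\Psi}H^2\leq2\int_{\mathcal D\setminus\mathcal G}e^{-2\Psi}H^2.
\]
Since $\Phi\downarrow\tau$ as $J\to\infty$, we obtain
\[
\mathcal I(\varepsilon')\leq2\int_{\mathcal D\setminus\mathcal G}e^{-2\tau}e^{|w|^2/(2\sigma)}H^2.
\]
The set $\mathcal D\setminus\mathcal G$ is covered by three parts.
\begin{itemize}
\item Where $\tau<1/\delta$, we have $r_\varepsilon^2/\sigma\leq2/\delta$. This part contributes at most $e^{4/\delta}\mathcal I(\varepsilon)$ to the integral.
\item Where $\sigma\geq1/4$, or $|w|\geq R_0$, or $d\geq1$, the integrand is bounded by \eqref{bounds}. In the last case we use $r_{\varepsilon'}\geq2\gamma_0$.
\item Where $z_n\leq-1$, one of $x_n,y_n$ is negative, so $H$ equals $G_1$ or $G_2$. The integrand is at most $C\sigma^{-n}e^{-c\varepsilon^2/\sigma}\leq C\varepsilon^{-2n}$.
\end{itemize}
Hence $\mathcal I(3\varepsilon/4)\leq C(\mathcal I(\varepsilon)+\varepsilon^{-2n})$, with $C$ independent of $\varepsilon$. For $\varepsilon_k=(3/4)^k$ this gives $\mathcal I(\varepsilon_k)\leq C\varepsilon_k^{-m_0}$ for some $m_0\geq n$.

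On $\mathcal D'$ we have $r_\varepsilon\leq2\gamma_0\varepsilon$. So $r_{\varepsilon_k}^2/\sigma$ is bounded on the part of $\mathcal D'$ where $\varepsilon_{k+1}^2\leq\sigma<\varepsilon_k^2$. The integral in the lemma is therefore at most $C\sum_k\varepsilon_k^{2m_0}\mathcal I(\varepsilon_k)<\infty$.
\end{proof}

\subsection{Completion of the proof of Proposition \ref{local}}
Let $S$ be the essential support of $q_1-q_2$ in $\mathcal B$, and suppose that $(0,e_n/4)\in S$. By (B), we have $S\subset\{x_n\geq0\}$. So $d$ attains its minimum $d_*\in[-1,-3/4]$ on $S$ at some point $(s_*,y_*)$. Put $U=H-G_2$. Then
\[
P_2U=0,\qquad P_1^\tr U=F:=-(q_1-q_2)(s,y)\,G_2.
\]
By \eqref{bounds}, Lemma~\ref{poly} also holds for $U$.

\smallskip\noindent\textbf{Step 1. Lowering the exponent.}
Use the type II weight with this $d_*$ and with $\kappa=2m_0+2$. As $J\to\infty$,
\[
e^{-2\Phi}\uparrow\sigma^{\varpi},\qquad\varpi=\tfrac{n-3}2+2\kappa(d-d_*).
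\]
For finite $J$ we have $e^{-2\Phi}\leq J^{8\kappa}\sigma^{2\kappa-1}$ on $\mathcal D$, so $\int_{\mathcal D'}e^{-2\Psi}U^2$ is finite. Let $\mathcal G$ be the set of $\delta$-regular points with $d<-1/2$. Then $\mathcal G^+\subset\mathcal D'$. Apply \eqref{west}, absorb the first term on its right side, and let $J\to\infty$. This gives
\begin{equation}\label{last}
\int_{\mathcal D'}\sigma^\varpi e^{|w|^2/(2\sigma)}U^2\leq2\int_{\mathcal D'\setminus\mathcal G}\sigma^\varpi e^{|w|^2/(2\sigma)}U^2+\int_{\mathcal D'}\sigma^{\varpi+1}e^{|w|^2/(2\sigma)}F^2.
\end{equation}

The first integral on the right is finite, for the following reasons.
\begin{itemize}
\item The points of $\mathcal D_0$ that are not regular, and the points with $\sigma\geq1/4$, have $\sigma$ bounded below. The integrand is bounded there.
\item Where $d\geq-1/2$, we have $\varpi\geq\kappa/2-1=m_0$, and Lemma~\ref{poly} applies.
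\item Where $|w|\geq R_0$, \eqref{bounds} gives $e^{|w|^2/(2\sigma)}U^2\leq Ce^{-c/\sigma}$.
\item Where $z_n\leq-1$, either $y_n<0$ and $U=0$, or $w_n\leq-1$, $x_n<0$ and $U=G_1-G_2$. In both cases $e^{|w|^2/(2\sigma)}U^2\leq Ce^{-c/\sigma}$.
\end{itemize}

On the support of $F$ we have $d(s,y)\geq d_*$, hence $d(\theta,z)\geq d_*-2(|w|+\sigma)$. Moreover
\[
\sigma^{-4\kappa(|w|+\sigma)}\leq Ce^{|w|^2/(10\sigma)}.
\]
By \eqref{bounds}, the last integrand in \eqref{last} is thus at most $C\sigma^{-(n+1)/2}e^{-|w|^2/(5\sigma)}$. Its integral in $w$ is at most $C\sigma^{-1/2}$, which is integrable. So the left side of \eqref{last} is finite.

\smallskip\noindent\textbf{Step 2. Passing to the diagonal.}
Choose a neighborhood $\mathcal U$ of $(s_*,y_*,0)$ in the variables $(\theta,z,w)$ on which $d<d_*+1/(4\kappa)$. There $\varpi\leq n/2-1$. We may assume that $\mathcal U$ lies in the section of $\mathcal D'$ at height $\sigma$ for all $\sigma<1/2$. By the Cauchy--Schwarz inequality,
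\[
\int_0^{1/2}\norm{U(\sigma)}_{L^1(\mathcal U)}^2\frac{d\sigma}\sigma\leq C\int_0^{1/2}\int_{\mathcal U}\sigma^{n/2-1}e^{|w|^2/(2\sigma)}U^2<\infty.
\]
The operator $L$ contains no derivative in $\sigma$, so the equation $LU=-F$ holds on almost every section. We can therefore choose $\sigma_k\to0$ such that it holds at $\sigma=\sigma_k$ and $\norm{U(\sigma_k)}_{L^1(\mathcal U)}\to0$.

Let $\chi\in C_0^\infty(\R^n)$ be supported close to $y_*$ and equal to $1$ near $y_*$. Let $v(s,y)$ be a test function supported so close to $(s_*,y_*)$ that $\chi(y)=1$ on its support. Test the equation at $\sigma=\sigma_k$ against $v(s,y)\chi(x)$. The coefficients of $L$ are smooth apart from the bounded potentials, so
\[
\Big|\iint(q_1-q_2)\,v\,\Big(\int G_2(s+2\sigma_k,x;s,y)\chi(x)\,dx\Big)dy\,ds\Big|\leq C\norm{U(\sigma_k)}_{L^1(\mathcal U)}.
\]
Letting $k\to\infty$ and using \eqref{initial}, we obtain $\iint(q_1-q_2)v=0$. Thus $q_1=q_2$ near $(s_*,y_*)$, which contradicts $(s_*,y_*)\in S$. \qed

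\section{Breaking the gauge class}\label{sbreak}

\begin{proof}[Proof of Corollary \ref{c1}]
The arguments are those of \cite{KLL,LL}. Theorem~\ref{t1} gives $b_1=S_\varphi b_2$ on $Q\times\R$, and it suffices to show that $\varphi=0$.

In case (a), evaluating at $\mu=\mu_*$ gives
\[
\rho\,\pd_t\varphi+\mathcal A(t)\varphi+q\varphi=0,\qquad q=\int_0^1\pd_\mu b_2(\cdot,\mu_*+s\varphi)\,ds.
\]
The initial and lateral values of $\varphi$ vanish, so $\varphi=0$.

In case (b), comparing the coefficients of $\mu^N$ and $\mu^{N-1}$ gives $b_{1,N}=b_{2,N}$ and $b_{1,N-1}=b_{2,N-1}+Nb_{1,N}\varphi$. So $\varphi$ vanishes on a dense set, and hence everywhere.
\end{proof}

\appendix
\section{Carleman estimates}

\begin{proof}[Proof of Lemma \ref{carl}]
We use the standard semiclassical calculus \cite[Chapter 4]{Zw} in $\mathbf x$, with $\mathbf t$ as a parameter. Put
\[
L_j=e^{-\psi_k/h}\mathcal P_{j,k}e^{\psi_k/h}=h\pd_{t_j}+Q_j.
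\]
Here $Q_j$ is a second order operator in $h\pd_{\mathbf x}$ whose coefficients are real and converge in $C^\infty(O)$. Its limiting symbol is $p_j(\zeta)$, with $\zeta=d\psi+i(0,\xi)$.

For $c\in\mathbb C^m$ let $L_c=\sum c_jL_j$ and $T_c=h^{-1}[L_c^*,L_c]$. The derivatives in $\mathbf t$ have constant coefficients, so $T_c$ is a differential operator in $h\pd_{\mathbf x}$ alone, with convergent coefficients. The Poisson bracket gives its limiting symbol,
\[
-2\psi''(X,\overline X),\qquad X=\sum c_j\nabla p_j(\zeta).
\]
For compactly supported $v$,
\begin{equation}\label{comm}
\langle T_cv,v\rangle\leq h^{-1}\norm{L_cv}^2,\qquad\re\langle Q_mv,v\rangle=\re\langle L_mv,v\rangle.
\end{equation}
Fix an open set $O'$ with $K\subset O'\Subset O$. Let $v\in C_0^\infty(O')$, and write $\mathcal N(v)=h^{-1/2}\sum_j\norm{L_jv}$.

\smallskip\noindent\textbf{Step 1. The gradient.}
The antisymmetric part of $Q_1$ has order one, because its coefficients are real. Hence $T=h^{-1}[L_1^*,L_1]$ has order two. For $A>0$, the quadratic part in $\xi$ of the limiting symbol of $T+A\re Q_m$ is
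\[
-2\psi''_{\mathbf{xx}}(\nabla B_1(\xi),\nabla B_1(\xi))+AB_m(\xi).
\]
By (H1) and compactness, this is positive definite on $\overline{O'}$ for large $A$. Integration by parts and \eqref{comm} give, for large $k$,
\begin{equation}\label{grad}
\norm{h\nabla_{\mathbf x}v}\leq C\big(\norm{v}+\mathcal N(v)\big).
\end{equation}

\smallskip\noindent\textbf{Step 2. The function.}
We claim that $\norm{v}\leq C\mathcal N(v)$ for large $k$. Otherwise there are, along a subsequence, functions $v_k$ with $\norm{v_k}=1$ and $\mathcal N(v_k)\to0$.

Fix a point of $\overline{O'}\times\R^N$. By (H2), one of the operators $\re Q_m$, $-\re Q_m$, or $T_c$ for a suitable constant $c$, has a positive limiting symbol near this point. Let $\chi(\mathbf t,\mathbf x,\xi)$ be smooth and supported in a small neighborhood of the point, and put $\tilde v_k=\chi(\mathbf t,\mathbf x,hD_{\mathbf x})v_k$. The commutators of the $L_j$ with this cutoff are $O(h)$ on $L^2$, so $\mathcal N(\tilde v_k)\to0$. By \eqref{comm}, the quadratic form of the chosen operator at $\tilde v_k$ has nonpositive upper limit. G\aa rding's inequality then gives $\tilde v_k\to0$ in $L^2$.

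By a finite partition of unity, the part of $v_k$ with frequencies $|hD_{\mathbf x}|\leq\Xi$ tends to zero, for every $\Xi$. By \eqref{grad}, the remaining part has norm at most $C/\Xi$. This contradicts $\norm{v_k}=1$. Together with \eqref{grad}, we have proved
\begin{equation}\label{sub}
\norm{v}+\norm{h\nabla_{\mathbf x}v}\leq C\mathcal N(v).
\end{equation}
By density, this holds for all $v$ supported in $O'$ with the regularity stated in the lemma.

\smallskip\noindent\textbf{Step 3. Localization.}
Let $\chi,\chi_1\in C_0^\infty(O')$, with $\chi=1$ on $K$ and $\chi_1=1$ near $\operatorname{supp}\chi$. Put
\[
\mathsf E=\chi_1\langle hD_{\mathbf x}\rangle^{-1}\chi,\qquad f=e^{-\psi_k/h}U,\qquad v=\mathsf Ef.
\]
The operator $\mathsf E$ has order $-1$, so $[L_j,\mathsf E]$ is $O(h)$ on $L^2$. Hence
\[
\mathcal N(v)\leq Ch^{1/2}\norm{f}_O+Ch^{-1/2}\sum_j\norm{L_jf}_O.
\]
By pseudolocality, $\norm{\chi f}\leq C(\norm{v}+\norm{h\nabla_{\mathbf x}v})+Ch\norm{f}_O$. These two inequalities and \eqref{sub} give \eqref{carlest}.
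\end{proof}

\begin{thebibliography}{CJLT}
\bibitem[Bu]{Bu} L. Buisson, \emph{Recovery of coefficients for a convection-diffusion equation from partial data}, arXiv:2607.13778.
\bibitem[CJLT]{CJLT} L. Chen, Y. Jiang, H. Liu and L. Tao, \emph{Determining Schr\"odinger potentials on Riemannian manifolds}, arXiv:2609.18711.
\bibitem[CK]{CK} M. Choulli and Y. Kian, \emph{Logarithmic stability in determining the time-dependent zero order coefficient in a parabolic equation from a partial Dirichlet-to-Neumann map. Application to the determination of a nonlinear term}, J. Math. Pures Appl. 114 (2018).
\bibitem[Da]{Da} E. B. Davies, \emph{Explicit constants for Gaussian upper bounds on heat kernels}, Amer. J. Math. 109 (1987).
\bibitem[Fe]{Fe} A. Feizmohammadi, \emph{An inverse boundary value problem for isotropic nonautonomous heat flows}, Math. Ann. 388 (2024).
\bibitem[FKU]{FKU} A. Feizmohammadi, Y. Kian and G. Uhlmann, \emph{Partial data inverse problems for reaction-diffusion and heat equations}, arXiv:2406.01387.
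\bibitem[H\"o]{Ho} L. H\"ormander, \emph{Pseudo-differential operators and non-elliptic boundary problems}, Ann. of Math. 83 (1966).
\bibitem[Is1]{Is1} V. Isakov, \emph{Completeness of products of solutions and some inverse problems for PDE}, J. Differential Equations 92 (1991).
\bibitem[Is2]{Is2} V. Isakov, \emph{On uniqueness in inverse problems for semilinear parabolic equations}, Arch. Rational Mech. Anal. 124 (1993).
\bibitem[JNS]{JNS} D. Johansson, J. Nurminen and M. Salo, \emph{Inverse problems for semilinear elliptic PDE with a general nonlinearity $a(x,u)$}, arXiv:2312.12196.
\bibitem[KLL]{KLL} Y. Kian, T. Liimatainen and Y.-H. Lin, \emph{On determining and breaking the gauge class in inverse problems for reaction-diffusion equations}, arXiv:2303.16115.
\bibitem[KU]{KU} Y. Kian and G. Uhlmann, \emph{Recovery of nonlinear terms for reaction diffusion equations from boundary measurements}, arXiv:2011.06039.
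\bibitem[LSU]{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.
\bibitem[LL]{LL} T. Liimatainen and Y.-H. Lin, \emph{Uniqueness results and gauge breaking for inverse source problems of semilinear elliptic equations}, arXiv:2204.11774.
\bibitem[LP]{LP} B. Liu and A. Purohit, \emph{Recovery of time-dependent coefficients for the convection-diffusion equation on conformally transversally anisotropic manifolds from partial data}, arXiv:2608.04970.
\bibitem[MPV]{MPV} R. K. Mishra, A. Purohit and M. Vashisth, \emph{Inverse problem for a time-dependent convection-diffusion equation in admissible geometries}, arXiv:2209.08780.
\bibitem[OA]{OA} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, September 2026, github.com/openai/math.
\bibitem[SS]{SS} J.-C. Saut and B. Scheurer, \emph{Unique continuation for some evolution equations}, J. Differential Equations 66 (1987).
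\bibitem[Su]{Su} Z. Sun, \emph{An inverse boundary-value problem for semilinear elliptic equations}, Electron. J. Differential Equations (2010).
\bibitem[Ze]{Ze} A. Zeriahi, \emph{Bases communes dans certains espaces de fonctions harmoniques et fonctions s\'epar\'ement harmoniques sur certains ensembles de $\mathbb C^n$}, Ann. Fac. Sci. Toulouse Math. 4 (1982).
\bibitem[ZDJ]{ZDJ} Y. Zheng, Z. Duan and S. Jing, \emph{Time-dependent potential recovery from local data on conformally transversally anisotropic manifolds}, arXiv:2608.09161.
\bibitem[Zw]{Zw} M. Zworski, \emph{Semiclassical analysis}, Amer. Math. Soc., 2012.
\end{thebibliography}

\end{document}
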